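\documentclass{amsart}

\usepackage{amssymb, amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{definition*}{Definition}
\newtheorem*{factA}{Fact A}
\newtheorem*{factB}{Fact B}

\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}

\title{A Cannon-Thurston map in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fibered hyperbolic 3-manifolds come with group invariant curves that fill the 2-sphere. We show that such curves also exist one dimension higher: a finite index subgroup of $\mathrm{O}(4,1;\ZZ)$ acts minimally on the circle, with a continuous equivariant map from the circle onto the 3-sphere. Almost every point has a single preimage. Seen from a cusp, the curve fills Euclidean 3-space by periodic furrows, in an order which we determine.
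\end{abstract}

\maketitle

\section{Introduction}

Cannon and Thurston \cite{CT} discovered that a curve filling the 2-sphere can have a whole lattice of M\"obius transformations as symmetries. Their curves come from hyperbolic 3-manifolds that fiber over the circle. When the fiber has punctures, the curve can be watched from a cusp. It then fills the plane by parallel furrows, travelled in alternating directions. This was shown by Cannon--Dicks \cite{CD} for punctured torus bundles (see also Dicks--Sakuma \cite{DS}), and by Gu\'eritaud \cite{Gu} for all bundles whose invariant foliations are singular only at the punctures.

It is natural to wonder whether all this is an accident of dimension three. The known constructions rest on fibrations, flows, foliations or veering triangulations, and on the topology of the plane. A hyperbolic 4-manifold of finite volume has positive Euler characteristic, so it cannot even fiber over the circle.

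In this paper we nevertheless construct a curve that fills the 3-sphere and is invariant under a lattice of $\mathrm{Isom}(\HH^4)$ (Theorem~\ref{thm:main}). The construction is explicit enough to give the analogue of the furrows (Theorem~\ref{thm:furrows}). Space is divided into layers, and each layer is plowed back and forth like the plane in \cite{Gu}.

\subsection{Invariant sphere-filling curves}
We use the following terminology; compare \cite{FMP, MSS}.

\begin{definition*}
A \emph{Cannon-Thurston map} for a lattice $\Gamma<\mathrm{Isom}(\HH^n)$ is a continuous equivariant map $f:\bS\to S^{n-1}=\partial_\infty\HH^n$, where $\bS$ is a circle on which $\Gamma$ acts minimally by orientation-preserving homeomorphisms.
\end{definition*}

Such a map is onto, because $\Gamma$ acts minimally on $S^{n-1}$. For $n=3$, the theorem of \cite{CT} was extended to cusped fibered manifolds by Alperin--Dicks--Porti \cite{ADP} in a first example, and by Bowditch \cite{Bo} in general. Further examples come from pseudo-Anosov and quasigeodesic flows (Fenley \cite{Fe}, Frankel \cite{Fr}), from Anosov foliations (Buckminster \cite{Bu}), and from veering triangulations (Manning--Schleimer--Segerman \cite{MSS}). Calegari--Loukidou \cite{CL} give a structure theory for a class of curves in the 2-sphere. Fenley--Mann--Potrie \cite{FMP} turn Cannon-Thurston maps of closed hyperbolic $n$-manifolds into Anosov flows, and point out that all known examples have $n\leq 3$. To our knowledge, the same was true of cusped manifolds.

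\subsection{A right-angled polytope}
Our lattice is a subgroup of a well-studied reflection group; see \cite{RT, PV, ERT} and \cite[\S 1]{IMM}.

\begin{factA}
There is a right-angled polytope $P\subset\HH^4$ of finite volume, with ten facets indexed by the vertices of the Petersen graph. Two facets are tangent at an ideal vertex of $P$ if they are joined in the graph, and they meet orthogonally otherwise. There are five ideal vertices, and their links are Euclidean cubes. The group $W$ generated by the reflections in the facets has finite index in $\mathrm{O}(4,1;\ZZ)$.
\end{factA}

We name the facets, and the reflections in them, $a_i$ and $b_i$ for $i\in\ZZ/5$, so that the tangent pairs are
$$\{a_i,a_{i+2}\},\qquad \{a_i,b_i\},\qquad \{b_i,b_{i+1}\}.$$
Let $v_i$ be the ideal vertex where $a_i$ and $b_i$ are tangent. The three pairs of opposite sides of its link are
\begin{equation}\label{eq:cusp}
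\{a_{i-1},a_{i+1}\},\qquad\{a_i,b_i\},\qquad\{b_{i-2},b_{i+2}\}.
\end{equation}

Let $\Gamma<W$ be the normal subgroup, of index $64$, of words in which each $b_i$ occurs an even number of times and the total number of letters $a_j$ is even. It contains the commutator subgroup $[W,W]$, which is torsion-free and has finite index.

\subsection{The main results}

\begin{theorem}\label{thm:main}
The lattice $\Gamma<\mathrm{Isom}(\HH^4)$ has a Cannon-Thurston map $f:\bS\to S^3$. It is also a Cannon-Thurston map for every finite index subgroup of $\Gamma$, in particular for the fundamental group of the hyperbolic 4-manifold $[W,W]\backslash\HH^4$.
\end{theorem}

Thus every hyperbolic 4-manifold commensurable with $\mathrm{O}(4,1;\ZZ)$ has a finite cover with an invariant sphere-filling curve. This includes the 24-cell manifolds of \cite{RT} and Ivan\v{s}i\'c's complement of five tori in the 4-sphere \cite{Iv}.

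\begin{theorem}\label{thm:fibers}
The map $f$ has the following properties:
\begin{enumerate}
\item Lebesgue almost every point of $S^3$ has exactly one preimage;
\item The number of preimages of a non-parabolic point is uniformly bounded;
\item The image of each nondegenerate closed interval is the closure of its interior, and intervals with disjoint interiors have images that meet in a null set.
\end{enumerate}
\end{theorem}

The last result describes the passages of $f$ through a parabolic point.

\begin{theorem}\label{thm:furrows}
Let $v$ be a parabolic point of $\Gamma$. One can identify $S^3$ conformally with $\RR^3\cup\{\infty\}$ so that $v=\infty$, so that $\Gamma$ contains the translations $\xi=(2,0,0)$, $\eta=(0,4,0)$, $\tau=(0,0,4)$, and so that the following holds. The set $f^{-1}(\infty)$ is countable, and its complementary intervals form a family $(I_{m,n})_{(m,n)\in\ZZ^2}$ such that:
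\begin{itemize}
\item $\xi I_{m,n}=I_{m,n+2}$, $\;\eta I_{m,n}=I_{m+2,n}$ and $\tau I_{m,n}=I_{m,n}$;
\item The \emph{furrow} $f(I_{m,n})$ lies within a uniformly bounded distance of the vertical line through $(n,2m,0)$. It is travelled from height $-\infty$ to $+\infty$ if $n$ is even, and from $+\infty$ to $-\infty$ if $n$ is odd;
\item For fixed $m$, the intervals $I_{m,n}$ lie end to end in an open interval $\Sigma_m$, called a \emph{layer}. They come in order of increasing $n$ if $m$ is even, and of decreasing $n$ if $m$ is odd;
\item The cyclic order of the layers is
$$\dots,\Sigma_{-2},\Sigma_0,\Sigma_2,\dots\quad\dots,\Sigma_3,\Sigma_1,\Sigma_{-1},\dots$$
\end{itemize}
\end{theorem}

By Theorem~\ref{thm:fibers}, the furrows form a periodic tiling of $\RR^3$.

\medskip

Here is the idea of the construction. Combinatorially, $P$ is a product of two pentagons in which five disjoint squares have been shrunk to ideal vertices (see Martelli \cite{Ma} and Erokhovets \cite{Er}). We let the two pentagons play different roles. The reflections $a_i$ generate a cocompact Fuchsian group, whose limit set in $S^3$ is a closed curve with double points at cusps. The walls of the reflections $b_i$ cut $\HH^4$ into \emph{blocks}, and each block carries a copy of this curve. The curves of two adjacent blocks agree on a Cantor set of parameters, and between those parameters they make \emph{closed} loops. We can therefore splice them, by running through each loop of one curve and then through its mirror image.

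The difficulty is to perform all splices at once, since the blocks are not arranged in a tree. It disappears because, in $P$, the loops along two orthogonal walls are always nested or disjoint. We record a point of the spliced curve by its parameter on every block. This device is modelled on the leftmost sections used by Thurston and Calegari--Dunfield \cite{CaD} to build universal circles for taut foliations.

\subsection*{Notation}
The images $gP$, for $g\in W$, are called \emph{tiles}. A \emph{wall} is the fixed hyperplane of a conjugate of some $b_i$, and $i$ is its \emph{type}. Hyperplanes fixed by conjugates of the $a_i$ will not be called walls. We fix a point $o$ inside $P$ and give $S^3$ the visual metric from $o$.

\subsection{Plan of the paper}
Section~\ref{sec:blocks} introduces the blocks and their curves. In Section~\ref{sec:circle} we build the circle $\bS$. Theorems \ref{thm:main}, \ref{thm:fibers} and \ref{thm:furrows} are proved in Sections \ref{sec:map}, \ref{sec:fibers} and \ref{sec:furrows} respectively. Section~\ref{sec:final} gives two consequences and says what remains open.

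\section{Blocks and their limit curves}\label{sec:blocks}

\subsection{Blocks}
Let $H=\langle a_i\rangle_{i\in\ZZ/5}$, and let $r:W\to H$ be the retraction that kills every $b_i$. A \emph{block} is the closure of a component of the complement of the walls. The block containing $P$ is $Y_*=\bigcup_{h\in H}hP$. Its stabilizer is $H$, and every block has the form $gY_*$. Blocks are convex right-angled polyhedra with infinitely many facets, which we call \emph{faces}. Two walls that meet are orthogonal and have types $i$ and $i\pm2$.

For $Y=gY_*$, let $\varepsilon_i(Y)\in\ZZ/2$ be the number of letters $b_i$ in $g$. The functions $\varepsilon_i$ are $\Gamma$-invariant. Crossing a face of type $i$ changes $\varepsilon_i$ and no other $\varepsilon_j$.

A \emph{gallery} is a sequence of blocks, each sharing a face with the next. A set of blocks is \emph{convex} if it contains all minimal galleries between its members. The blocks are the chambers of the right-angled reflection group $\ker r$, so their adjacency graph is the 1-skeleton of a CAT(0) cube complex. We will use the following standard consequences \cite{Da, Ch}.

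\begin{factB}
A gallery is minimal if and only if it crosses no wall twice. Two minimal galleries with the same ends are related by moves that exchange the two ways around the intersection of two faces. Every finite set of blocks lies in a finite convex set. If $D$ is a nonempty convex set and $Z$ is a block, there is a block $Y\in D$, the \emph{projection} of $Z$, such that every wall separating $Z$ from $Y$ separates $Z$ from all of $D$.
\end{factB}

\subsection{Folding blocks onto the plane}
The group $H$ also acts on $\HH^2$, as the reflection group of a regular right-angled pentagon $\Pi$. Let $C=\partial_\infty\HH^2$, with a fixed orientation; $r(\Gamma)$ preserves this orientation. A \emph{line of type $i$} is the fixed geodesic of a conjugate of $a_i$ in $H$. It crosses lines of types $i-1$ and $i+1$ alternately, and no others. The fixed line of $a_i$ is the axis of $a_{i-1}a_{i+1}$. Since $H$ is discrete, it follows that distinct lines have no common endpoint. We call a point of $C$ \emph{special} if it is an endpoint of a line, and \emph{generic} otherwise.

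We \emph{fold} the tile $gP$ to the pentagon $r(g)\Pi$. This is a bijection from the tiles of any one block to the pentagons, and two tiles that share a facet in a wall fold to the same pentagon. For a face $F$, let $\Omega_F\subset\HH^2$ be the union of the pentagons obtained by folding the tiles that have a facet in $F$.

Suppose $F$ has type $i$. The facet $b_i$ meets every $a_j$ except $a_i$, so in moving along $F$ from tile to tile one may cross every $a_j$ except $a_i$. Hence $\Omega_F$ is the closure of a component of the complement of the lines of type $i$. For each block, this gives a bijection between its faces of type $i$ and these components.

Each boundary line of $\Omega_F$ cuts off an open arc of $C$ on the side away from $\Omega_F$. We call these arcs the \emph{gaps} of $F$. Their closures, the \emph{closed gaps}, are pairwise disjoint. The complement of the gaps is the set $\Lambda_F$ of ideal points of $\Omega_F$. To summarize:

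\begin{center}
\begin{tabular}{r|l}
\emph{In a block of $\HH^4$} & \emph{In $\HH^2$}\\ \hline
Tiles & Pentagons\\
Faces $F$ of type $i$ & Regions $\Omega_F$ bounded by lines of type $i$\\
Ideal vertices & Lines
\end{tabular}
\end{center}

\subsection{The curve of a block}
The existence of the next maps is a case of Floyd's theorem \cite{Fl}. We include the short proof available here.

\begin{proposition}\label{prop:curve}
Every block $Y$ has a continuous map $f_Y:C\to S^3$, with values in the ideal boundary of $Y$, such that:
\begin{enumerate}
\item $f_{gY}\circ r(g)=g\circ f_Y$ for all $g\in W$;
\item The two endpoints of any line have the same image under $f_Y$;
\item If $Y,Y'$ share a face $F$ lying in a wall $w$, then $f_Y(t)=f_{Y'}(t)\in\partial_\infty w$ for all $t\in\Lambda_F$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\ell$ be a line, fixed by the reflection $s\in H$, and let $\hat\ell$ be the hyperplane of $\HH^4$ fixed by $s$. For $h\in H$, the line $\ell$ separates $h\Pi$ from $\Pi$ if and only if $\hat\ell$ separates $hP$ from $P$. Indeed, both conditions say that $sh$ is shorter than $h$.

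Let $t\in C$. The ray from the center of $\Pi$ to $t$ crosses infinitely many lines $\ell_k$. The hyperplanes $\hat\ell_k$ leave every compact set, so the half-spaces beyond them have diameters tending to $0$ in the ball model. If $h_n\Pi\to t$, then $h_no$ eventually lies in each of these half-spaces. It therefore converges to a point $f_{Y_*}(t)$ that depends only on $t$. The open arc beyond $\ell_k$ is a neighborhood of $t$ and is mapped into the closed ball beyond $\hat\ell_k$. So $f_{Y_*}$ is continuous, and it is clearly $H$-equivariant. We can now define $f_{gY_*}=g\circ f_{Y_*}\circ r(g)^{-1}$, and (1) holds.

It suffices to check (2) and (3) for $Y=Y_*$. The endpoints of the fixed line of $a_i$ are fixed by $a_{i-1}a_{i+1}$. By \eqref{eq:cusp}, this element acts on $\HH^4$ as a parabolic fixing $v_i$. So both endpoints are sent to $v_i$, and (2) follows by equivariance. If $t\in\Lambda_F$, we can choose the pentagons $h_n\Pi$ in $\Omega_F$. The points $h_no$ then stay at a fixed distance from $w$, so $f_Y(t)\in\partial_\infty w$. By (1), $f_{Y'}$ is the reflection of $f_Y$ in $w$. This gives (3).
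\end{proof}

By (2), the curve $f_Y$ maps each closed gap to a closed loop.

\section{The circle of sections}\label{sec:circle}

Identify $C$ with $\RR/\ZZ$, respecting orientations. In this section and the next we lift the gaps, the sets $\Lambda_F$ and the special points to $\RR$, keeping their names. We regard each $f_Y$ as a periodic function on $\RR$.

\subsection{Ports}
When two curves are spliced, each must wait at one end of a gap while the other runs through its loop. We first choose the waiting places.

\begin{definition}\label{def:port}
Let $F$ be a face of type $i$ of a block $Y$, and let $(p,q)$ be a gap of $F$, with $p<q$. The \emph{port} of this gap \emph{in $Y$} is $q$ if $\varepsilon_i(Y)=0$, and $p$ if $\varepsilon_i(Y)=1$. We also call it a port of $F$ in $Y$.
\end{definition}

The two blocks that share $F$ have their ports at opposite ends of each gap.

\begin{proposition}\label{prop:ports}
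Let $Y$ be a block and $t$ a special point.
\begin{enumerate}
\item The point $t$ is a port in $Y$ of exactly one face of $Y$. We denote this face by $F(Y,t)$, and the wall containing it by $w(Y,t)$.
\item If $Y,Y'$ share a face $F$ and $t$ lies in no closed gap of $F$, then $w(Y,t)=w(Y',t)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\gamma$ be the line ending at $t$, and $i$ its type. Exactly two faces of $Y$ have a gap ending at $t$, namely the faces of type $i$ whose regions border $\gamma$. One of these gaps starts at $t$ and the other stops at $t$. Both are governed by the same number $\varepsilon_i(Y)$, so $t$ is the port of exactly one. This proves (1).

For (2), let $j$ be the type of $F$. We have $j\neq i\pm1$: the lines of either of these types that cross $\gamma$ cut off arbitrarily small neighborhoods of $t$, so $t$ is not an ideal point of any region they bound. Thus $\gamma$ crosses no boundary line of $\Omega_F$. As $t$ lies in no closed gap, $\gamma$ must lie in the interior of $\Omega_F$. This rules out $j=i$, so $j=i\pm2$.

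Put $E=F(Y,t)$. Some pentagon with a side on $\gamma$ lies in $\Omega_E$, and it also lies in $\Omega_F$. The corresponding tile of $Y$ has facets in both $E$ and $F$, and these facets are orthogonal. So the reflection $s$ in $F$ preserves the wall of $E$. The face $sE$ of $Y'$ has the same type and the same region as $E$, and $\varepsilon_i(Y')=\varepsilon_i(Y)$. Hence $F(Y',t)=sE$.
\end{proof}

\begin{definition}\label{def:section}
A \emph{section} is a family $x=(x_Y)$ of real numbers, indexed by the blocks, such that whenever $Y,Y'$ share a face $F$, at least one of the following holds:
\begin{itemize}
\item $x_Y=x_{Y'}\in\Lambda_F$;
\item $x_Y$ and $x_{Y'}$ lie in the same closed gap of $F$, and either $x_Y$ is its port in $Y$, or $x_{Y'}$ is its port in $Y'$.
\end{itemize}
We call such a pair $(x_Y,x_{Y'})$ \emph{compatible}.
\end{definition}

The set of compatible pairs is obtained from the diagonal of $\RR^2$ by replacing, for each gap $(p,q)$, the diagonal of the square $[p,q]^2$ with a path along two of its sides. In particular this set is closed, and compatible numbers differ by less than $1$. Moreover, there are no compatible pairs $(s,s')$ and $(t,t')$ with $s<t$ and $s'>t'$.

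Let $\varphi_{Y,Y'}:\RR\to\Lambda_F$ be the map that sends each closed gap of $F$ to its port in $Y'$ and fixes all other points. The pair $(t,\varphi_{Y,Y'}(t))$ is always compatible. Conversely, for any section $x$,
\begin{equation}\label{eq:forced}
\text{if $x_Y$ is not a port of $F$ in $Y$, then } x_{Y'}=\varphi_{Y,Y'}(x_Y).
\end{equation}

\subsection{Transport along galleries}
The next proposition is the reason why the splices fit together.

\begin{proposition}\label{prop:transport}
The composition of the maps $\varphi$ along a minimal gallery from $Y$ to $Z$ depends only on $Y$ and $Z$. Denote it by $\varphi_{Y,Z}$. For every $t\in\RR$, the family $x^{Y,t}=(\varphi_{Y,Z}(t))_Z$ is a section, with value $t$ at $Y$.
\end{proposition}
\begin{proof}
By Fact~B, it is enough to compare the two ways around the intersection of two faces $F,F'$ of a block, of types $i$ and $i+2$. Reflecting $F$ in $F'$ changes neither its region nor the values of $\varepsilon_i$ on its two sides. So both ways use the same map $\varphi$ to cross the wall of $F$, and likewise the same map $\varphi'$ to cross the wall of $F'$. We must show that $\varphi$ and $\varphi'$ commute.

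Some tile has facets in both $F$ and $F'$, so $\Omega_F$ and $\Omega_{F'}$ have a pentagon in common. Their boundary lines have types $i$ and $i+2$, hence neither cross nor share an endpoint. It follows that a closed gap of $F$ and a closed gap of $F'$ are either disjoint, or one lies in the interior of the other.

If $t$ lies in no closed gap of either face, both maps fix it. Otherwise let $J$ be the largest such closed gap containing $t$; say it belongs to $F'$. Every closed gap of $F$ that meets $J$ lies in the interior of $J$. So $\varphi$ maps $J$ into itself and fixes its endpoints, while $\varphi'$ sends all of $J$ to one endpoint. Both compositions send $t$ to that endpoint.

Finally, any two adjacent blocks are, in some order, the last two blocks of a minimal gallery from $Y$. The values of $x^{Y,t}$ on them are therefore compatible.
\end{proof}

We may think of a special value $x_Y$ as an arrow pointing from $Y$ to the wall $w(Y,x_Y)$. It determines the section on the whole near side of that wall.

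\begin{proposition}\label{prop:propagate}
Let $x$ be a section, $Y,Z$ two blocks, and $t=x_Y$. Suppose that $t$ is generic, or that $w(Y,t)$ does not separate $Y$ from $Z$. Then $x_Z=\varphi_{Y,Z}(t)$, and one of the following holds:
\begin{enumerate}
\item[(a)] $x_Z=t$ and $f_Z(t)=f_Y(t)$; moreover $w(Z,t)=w(Y,t)$ if $t$ is special;
\item[(b)] $x_Z$ is special and $w(Z,x_Z)$ separates $Z$ from $Y$.
\end{enumerate}
\end{proposition}
\begin{proof}
We use induction on the distance from $Y$ to $Z$. If $Z=Y$, then (a) holds. Otherwise let $U$ precede $Z$ in a minimal gallery from $Y$. Let $F$ be their common face and $w$ its wall. Every wall separating $Y$ from $U$ separates $Y$ from $Z$, so the proposition applies to $U$.

The value $x_U$ is not a port of $F$ in $U$. In case (a) for $U$, this is because $w$ separates $Y$ from $Z$. In case (b) for $U$, it is because $w$ does not separate $Y$ from $U$. By \eqref{eq:forced}, $x_Z=\varphi_{U,Z}(x_U)=\varphi_{Y,Z}(t)$.

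If $x_U$ lies in a closed gap of $F$, then $x_Z$ is a port of $F$ in $Z$, and (b) holds. If not, then $x_Z=x_U\in\Lambda_F$. By Propositions \ref{prop:curve}.(3) and \ref{prop:ports}.(2), whichever of (a), (b) holds for $U$ then holds for $Z$.
\end{proof}

In particular, if $t$ is generic, $x^{Y,t}$ is the only section with value $t$ at $Y$.

\subsection{The circle}
Let $\widetilde\bS$ be the set of sections, with the product topology. The group $\ZZ$ acts on it by adding constants, and we put $\bS=\widetilde\bS/\ZZ$. Since $|x_Y-x_{Y_*}|$ is at most the gallery distance $d(Y,Y_*)$, the space $\bS$ is compact.

\begin{proposition}\label{prop:circle}
The space $\bS$ is a circle, and each evaluation map $\pi_Y:\bS\to C$ is monotone of degree one. For every nonempty open interval $I$ of $\bS$, there are a block $Y$ and a nonempty open interval $J\subset\RR$ such that $x^{Y,t}\in I$ for all $t\in J$.
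\end{proposition}
\begin{proof}
We first show that any two sections $x,x'$ satisfy $x\leq x'$ or $x'\leq x$ coordinatewise. If not, choose blocks $Y,Z$, as close as possible, with $x_Y<x'_Y$ and $x_Z>x'_Z$. They are not adjacent. Let $U$ follow $Y$ in a minimal gallery to $Z$, so that $x_U=x'_U$ by minimality. As $x_Y\neq x'_Y$, \eqref{eq:forced} shows that $x_U$ is a port in $U$ of the face shared with $Y$. The wall of this face does not separate $U$ from $Z$. Proposition~\ref{prop:propagate} now gives $x_Z=x'_Z$, a contradiction.

Choose weights $c_Y>0$ with $\sum c_Y=1$ and $\sum c_Y\,d(Y,Y_*)<\infty$, and put $\Theta(x)=\sum c_Yx_Y$. The map $\Theta:\widetilde\bS\to\RR$ is continuous and strictly increasing, and it commutes with adding integers. Its image is closed because $\bS$ is compact. If $x\leq x'$ are distinct, then $x_Y<x'_Y$ for some $Y$, and $x^{Y,t}$ lies strictly between $x$ and $x'$ for all $t\in(x_Y,x'_Y)$. So the image of $\Theta$ has no complementary interval, and $\Theta$ induces a homeomorphism $\bS\to\RR/\ZZ$. The other assertions follow.
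\end{proof}

An element $g\in\Gamma$ preserves the functions $\varepsilon_i$. The map $r(g)$ preserves the orientation of $C$ and takes $\Omega_F$ to $\Omega_{gF}$. So if $\tilde g$ is a lift of $r(g)$ to $\RR$, the formula
$$(g\cdot x)_{gY}=\tilde g(x_Y)$$
takes sections to sections. Changing the lift adds an integer. We thus obtain an action of $\Gamma$ on $\bS$ by orientation-preserving homeomorphisms, with $\pi_{gY}\circ g=r(g)\circ\pi_Y$.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:map}

\subsection{Continuity}
Let $\bS^\circ\subset\bS$ be the set of sections that have a generic value at some block. It is $\Gamma$-invariant, and dense by Proposition~\ref{prop:circle}. For $x\in\bS^\circ$, define
$$f(x)=f_Z(x_Z),\quad\text{where $Z$ is any block such that $x_Z$ is generic.}$$
This does not depend on $Z$, since case (b) of Proposition~\ref{prop:propagate} cannot occur between two such blocks. By Proposition~\ref{prop:curve}.(1), $f$ is $\Gamma$-equivariant.

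For a nonempty convex set $D$ of blocks, consider the half-spaces that are bounded by a wall and contain no block of $D$. Let $\delta(D)$ be the supremum of the diameters of their ideal boundaries.

\begin{proposition}\label{prop:approx}
If $D$ is finite, there is a continuous map $f_D:\bS\to S^3$ which is within $\delta(D)$ of $f$ at every point of $\bS^\circ$.
\end{proposition}
\begin{proof}
For $Y\in D$, let $K_Y\subset\bS$ be the set of sections $x$ with the following property: whenever $U,U'\in D$ share a face $F$ whose wall separates $U'$ from $Y$, we have $x_{U'}\in\Lambda_F$. This set is closed.

Let $x\in\bS^\circ$, with $x_Z$ generic, and let $Y$ be the projection of $Z$ to $D$. We claim that $x\in K_Y$. Take $U,U',F$ as above. The wall of $F$ separates two blocks of $D$, so it does not separate $Z$ from $Y$. Hence $U$ precedes $U'$ in a minimal gallery from $Z$. As $x=x^{Z,x_Z}$, we get $x_{U'}=\varphi_{U,U'}(x_U)\in\Lambda_F$, as claimed. The finitely many closed sets $K_Y$ therefore cover $\bS^\circ$, hence all of $\bS$.

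Next, suppose $x\in K_Y\cap K_{Y'}$. Let $U,U'$ be consecutive blocks of a minimal gallery from $Y$ to $Y'$, with common face $F$. They belong to $D$, and both $x_U$ and $x_{U'}$ lie in $\Lambda_F$. These two numbers are compatible, so they are equal or are the two ends of one gap. In either case $f_U(x_U)=f_{U'}(x_{U'})$, by Proposition~\ref{prop:curve}.(2)--(3). It follows that $f_Y(x_Y)=f_{Y'}(x_{Y'})$. So the formula
$$f_D(x)=f_Y(x_Y)\quad\text{for }x\in K_Y$$
defines a continuous map on $\bS$.

Finally, take $x$, $Z$ and $Y$ as in the second paragraph, and apply Proposition~\ref{prop:propagate} from $Z$ to $Y$. In case (a), $f_D(x)=f(x)$. In case (b), the wall $w=w(Y,x_Y)$ separates $Z$ from $Y$, hence from all of $D$. The point $f_D(x)=f_Y(x_Y)$ lies in $\partial_\infty w$ by Proposition~\ref{prop:curve}.(3), and $f(x)$ lies in the ideal boundary of $Z$. Both points thus belong to the ideal boundary of the half-space that is bounded by $w$ and contains $Z$. Their distance is at most $\delta(D)$.
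\end{proof}

The curve $f_D$ is the result of splicing the curves of all blocks in $D$. Choose a finite convex set $D_R$ that contains all blocks meeting the ball of radius $R$ around $o$. The half-spaces that define $\delta(D_R)$ miss this ball, so $\delta(D_R)\to0$ as $R\to\infty$. Since $\bS^\circ$ is dense, the maps $f_{D_R}$ converge uniformly on $\bS$. Their limit is a continuous extension of $f$, which we still call $f$. It is equivariant by density. Its image is closed and $\Gamma$-invariant, hence equal to $S^3$.

\subsection{Minimality}
Call $x\in\bS$ \emph{simple} if it is the only preimage of $f(x)$.

\begin{proposition}\label{prop:simple}
Simple points are dense in $\bS$.
\end{proposition}
\begin{proof}
Let $\Gamma_Y$ be the stabilizer in $\Gamma$ of a block $Y$. The retraction $r$ maps it isomorphically to the orientation-preserving subgroup of $H$. In particular $\Gamma_Y$ is non-elementary, so it contains a loxodromic element $g$. Let $z^+,z^-\in S^3$ be the attracting and repelling points of $g$, and $t^+,t^-\in C$ those of $r(g)$. The points $t^\pm$ are generic. Otherwise a power of $r(g)$ would be conjugate to a power of some $a_{i-1}a_{i+1}$, and $g$ would be parabolic.

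Thus $\pi_Y^{-1}(t^\pm)$ is a single point $x^\pm$. As $\pi_Y\circ g=r(g)\circ\pi_Y$, it follows that $g^{\pm k}x\to x^\pm$ as $k\to+\infty$, for every $x\neq x^\mp$. Applying this to some $x\notin\{x^+,x^-\}$ with $f(x)\notin\{z^+,z^-\}$, we find that $f(x^\pm)=z^\pm$. If $x\neq x^+$, then $g^{-k}f(x)\to z^-$, so $f(x)\neq z^+$. Hence $x^+=x^{Y,t^+}$ is simple.

As $g$ ranges over a conjugacy class of $\Gamma_Y$, the points $t^+$ are dense in $C$. We conclude by the last assertion of Proposition~\ref{prop:circle}.
\end{proof}

Let $K\subset\bS$ be a nonempty closed set, invariant under a finite index subgroup of $\Gamma$. That subgroup acts minimally on $S^3$, so $f(K)=S^3$. Hence $K$ contains every simple point, and $K=\bS$. This completes the proof of Theorem~\ref{thm:main}.

\section{The fibers of the Cannon-Thurston map}\label{sec:fibers}

We now prove Theorem~\ref{thm:fibers} by zooming in at a point of the sphere. For closed manifolds, the analogue of part (2) is due to Fenley--Mann--Potrie \cite{FMP}.

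\begin{proposition}\label{prop:zoom}
Let $z\in S^3$ have at least $k\geq2$ preimages. Suppose that $g_n\in\Gamma$ satisfy $g_nz\to\alpha$, and $g_n\zeta\to\beta$ for all $\zeta\neq z$, where $\alpha\neq\beta$. Then there are $2k$ distinct points of $\bS$ whose images, in cyclic order, are alternately $\alpha$ and $\beta$.
\end{proposition}
\begin{proof}
Take $k$ preimages of $z$. By Proposition~\ref{prop:simple}, each of the $k$ arcs between them contains a point whose image is not $z$. Apply $g_n$ to these $2k$ points, and pass to a subsequence along which they all converge. The limits are mapped alternately to $\alpha$ and $\beta$. So none of the $2k$ arcs between consecutive points shrinks to a point, and the limits are distinct.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fibers}]
Consider a geodesic ray toward $z$. Suppose that its unit tangent vectors, at times tending to infinity, are taken by elements $g_n\in\Gamma$ to a convergent sequence. Then the $g_n$ are as in Proposition~\ref{prop:zoom}, where $\alpha$ and $\beta$ are the forward and backward endpoints of the limit vector.

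By ergodicity of the geodesic flow, for almost every $z$ every unit vector is such a limit. We may then take for $\alpha$ the image of a simple point, and $z$ cannot have two preimages. This is (1).

There is a compact subset of $\Gamma\backslash\HH^4$ to which every ray toward a non-parabolic point returns at arbitrarily large times. For such a point $z$, we can thus arrange that the distance from $\alpha$ to $\beta$ exceeds a positive constant independent of $z$. Uniform continuity of $f$ then bounds $k$. This is (2).

If $x$ is a simple point in the interior of an interval $I$, then $f(x)$ does not lie in the compact set $f(\bS\smallsetminus\operatorname{int}I)$. So it is an interior point of $f(I)$. Together with Proposition~\ref{prop:simple} and (1), this gives (3).
\end{proof}

\section{The view from a cusp}\label{sec:furrows}

In this section we prove Theorem~\ref{thm:furrows}. We now write $x_Y$ for $\pi_Y(x)\in C$. These values determine $x\in\bS$, because the real numbers compatible with a given one lie in an interval of length less than $1$.

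\begin{remark}\label{rem:determined}
Let $D$ be a nonempty convex set of blocks. Suppose that for every $Y\in D$, the value $x_Y$ is a port in $Y$ of a face shared with another block of $D$. Then $x$ is determined by its values on $D$. Indeed, if $Y$ is the projection to $D$ of a block $Z$, then $w(Y,x_Y)$ does not separate $Y$ from $Z$, and Proposition~\ref{prop:propagate} gives $x_Z$.
\end{remark}

\subsection{Coordinates}
The point $v$ lies in the $W$-orbit of some $v_i$. Send it to $\infty$, so that the tiles with vertex $v$ lie over the unit cubes of $\RR^3$. By \eqref{eq:cusp}, we can choose coordinates $(u_1,u_2,u_3)$ in which the facets of these tiles are arranged as follows:

\begin{center}
\begin{tabular}{r|l}
\emph{Planes} & \emph{Facets}\\ \hline
$u_1\in\ZZ$ & $a_{i-1}$ and $a_{i+1}$, alternately\\
$u_2\in\ZZ$ & $b_i$ for even $u_2$, and $a_i$ for odd $u_2$\\
$u_3\in\ZZ$ & $b_{i-2}$ and $b_{i+2}$, alternately.
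\end{tabular}
\end{center}

Counting letters, we see that $\xi,\eta,\tau\in\Gamma$ and that $r(\eta)=r(\tau)=1$. The tiles with vertex $v$ fold to the pentagons that have a side on a certain line $\gamma$ of type $i$. The element $r(\xi)$ translates along $\gamma$ by two pentagons.

The blocks with vertex $v$ are the blocks $Y_{m,k}$ lying over $\RR\times[2m,2m+2]\times[k,k+1]$. They form a convex set, and so do those with a fixed $m$. Moving the origin if necessary, we assume that $\varepsilon_i(Y_{m,k})\equiv m \pmod 2$.

The face between $Y_{m,k-1}$ and $Y_{m,k}$, which we call \emph{horizontal}, has a region containing $\gamma$ in its interior. The face between $Y_{m-1,k}$ and $Y_{m,k}$ has a region bordering $\gamma$, on a side which alternates with $m$. Let $C_m\subset C$ be the open arc on that side, so that $C_{m+2}=C_m$ and $C_{m+1}$ is a gap of this face. Name the endpoints of $\gamma$ so that $C_1$ runs from $p$ to $q$, and $C_0$ from $q$ to $p$. For both parities of $m$, Definition~\ref{def:port} gives:
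\begin{equation}\label{eq:pq}
\text{the port of the gap $C_{m+1}$ is $p$ in $Y_{m-1,k}$, and $q$ in $Y_{m,k}$.}
\end{equation}

\subsection{Layers}
Define the open interval $\Sigma_m=\pi_{Y_{m,0}}^{-1}(C_m)$. Consider the blocks $Y_{m-1,k}$ and $Y_{m,k}$, for $k\in\ZZ$, and the faces between them. Any closed gap of these faces that meets $C_m$ is contained in $C_m$. So a section with a value in $C_m$ on one of these blocks has values in $C_m$ on all of them. Consequently $\xi$ and $\tau$ preserve $\Sigma_m$, and $\eta\Sigma_m=\Sigma_{m+2}$.

By \eqref{eq:forced} and \eqref{eq:pq}, a section in $\Sigma_m$ has value $q$ on $Y_{m',k}$ for $m'>m$, and value $p$ for $m'<m-1$. So the intervals $\Sigma_m$ are pairwise disjoint.

A section that lies in no $\Sigma_m$ takes only the values $p$ and $q$ on the blocks $Y_{m,k}$. These values do not depend on $k$, and the value $q$ at $m-1$ forces the value $q$ at $m$. They determine the section by Remark~\ref{rem:determined}. The only possible sections of this kind are therefore:
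\begin{itemize}
\item for each $m\in\ZZ$, a section $x^{(m)}$ equal to $p$ on $Y_{m',k}$ for $m'<m$, and to $q$ for $m'\geq m$;
\item a section $x^{(+\infty)}$ equal to $p$ on all $Y_{m,k}$, and a section $x^{(-\infty)}$ equal to $q$ on all of them.
\end{itemize}
As $x$ tends to an end of $\Sigma_m$, its values on $Y_{m-1,0}$ and $Y_{m,0}$ tend together to $p$, or together to $q$. Hence $\Sigma_m$ runs from $x^{(m-1)}$ to $x^{(m+1)}$ if $m$ is even, and from $x^{(m+1)}$ to $x^{(m-1)}$ if $m$ is odd. Also $x^{(m)}\to x^{(\pm\infty)}$ as $m\to\pm\infty$. This gives the cyclic order of the layers stated in Theorem~\ref{thm:furrows}. The complement of the layers is countable and is fixed pointwise by $\tau$.

\subsection{The vertical translation on a layer}
Fix $m$, and write $x_k$ for the value of $x$ on $Y_{m,k}$. Let $F_k$ be the horizontal face between $Y_{m,k-1}$ and $Y_{m,k}$.

Consider the row of pentagons along $\gamma$ on the side of $C_m$. Each has two sides that do not touch $\gamma$, of types $i-2$ and $i+2$. Each of these sides continues straight into a neighboring pentagon of the row. They therefore lie on a chain of lines $(\alpha_n)_{n\in\ZZ}$ of alternating types, each crossing the next, and $r(\xi)$ shifts the chain by two. Let $A_n\subset C_m$ be the open arc cut off by $\alpha_n$. We number the chain in the positive direction of $C_m$, and so that $A_n$ is a gap of $F_k$ whenever $n\equiv k \pmod 2$.

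The arcs $A_{n-1}$ and $A_{n+1}$ are disjoint, and each contains an endpoint of $A_n$. So the initial point of $A_n$ lies in $A_{n-1}$, and its final point lies in $A_{n+1}$. The arcs $A_n$ cover $C_m$, and the open intervals
$$U_n=\{x\in\bS : x_0\in A_n\}$$
cover $\Sigma_m$.

\begin{proposition}\label{prop:fixed}
Each $U_n$ contains exactly one fixed point $y_n$ of $\tau$. For all $x\in U_n$, as $j\to+\infty$, we have $\tau^{-j}x\to y_n$ if $n$ is odd, and $\tau^jx\to y_n$ if $n$ is even.
\end{proposition}
\begin{proof}
Put $e_k=1$ if the ports of $F_k$ in $Y_{m,k}$ are the final points of the gaps, and $e_k=-1$ if they are the initial points. The faces $F_k$ and $F_{k+2}$ have the same type, and $F_{k+1}$ has a different one. Hence $e_{k+2}=-e_k$, and any four consecutive $e_k$ add up to $0$.

Suppose $x_{k-1}\in A_l$ with $l\equiv k\pmod 2$. By \eqref{eq:forced}, $x_k$ is the port of $A_l$ in $Y_{m,k}$. It lies in $A_{l+e_k}$, which is a gap of $F_{k+1}$, so the process can be repeated.

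Let $n$ be odd and $x\in U_n$. By the above, the sequence $(x_k)_{k\geq1}$ does not depend on $x$, has period $4$, and satisfies $x_4\in A_n$. Extend it to a periodic sequence $(\sigma_k)_{k\in\ZZ}$. Each $\sigma_k$ is a port of $F_k$ in $Y_{m,k}$, so by Remark~\ref{rem:determined} at most one section has the values $\sigma_k$. As $(\tau^{-j}x)_k=x_{k+4j}$, every accumulation point of the sequence $\tau^{-j}x$ has these values. Hence $\tau^{-j}x$ converges to a point $y_n$ independent of $x$. This point is fixed by $\tau$, and lies in $U_n$ because $\sigma_0\in A_n$. There can be no other fixed point in $U_n$.

For even $n$, the arc $A_n$ is a gap of $F_0$. The same argument applies, going down through $F_0,F_{-1},\dots$ instead of up.
\end{proof}

Thus the fixed points of $\tau$ in $\Sigma_m$ are the points $y_n$. They are alternately attracting and repelling, hence distinct, and they come in the order of their indices. On the intervals $(y_n,y_{n+1})$, the map $\tau$ moves points alternately backward and forward.

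\subsection{Proof of Theorem~\ref{thm:furrows}}
The intervals $(y_n,y_{n+1})$, for all $m$, are the complementary intervals of the countable set of fixed points of $\tau$. We now relabel them as $I_{m,n}$.

Relative to the orientation of $C$, the translation $r(\xi)$ moves the arcs $C_0$ and $C_1$ in opposite directions. Reversing the $u_1$-axis if necessary, we assume that it moves $C_0$ forward. Number the intervals of $\Sigma_0$ in increasing order and those of $\Sigma_1$ in decreasing order, giving even numbers to the intervals on which $\tau$ moves forward. Transport this numbering to the other layers by $\eta$. The first, third and fourth items of the theorem then hold.

Since $\tau$ fixes no point of $\RR^3$, its fixed points in $\bS$ are sent to $\infty$. Let us show that $f$ omits $\infty$ on each $I_{m,n}$. By Proposition~\ref{prop:simple}, $I_{m,n}$ contains a component $J$ of $\bS\smallsetminus f^{-1}(\infty)$. The set $f(J)$ is unbounded in $\RR^3$. So there are a compact set $K\subset\RR^3$ and infinitely many elements $g$ of the lattice $L=\langle\xi,\eta,\tau\rangle$ such that $gJ$ meets $f^{-1}(K)$. But the compact set $f^{-1}(K)$ meets only finitely many components of $\bS\smallsetminus f^{-1}(\infty)$. Hence some nontrivial element of $L$ preserves $J$. It preserves $I_{m,n}$, so it is a power of $\tau$. Such a power has no fixed point in $I_{m,n}$, and therefore $J=I_{m,n}$.

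Finally, $f\circ\tau=f+(0,0,4)$ on $I_{m,n}$, and $\tau$ acts cocompactly on this interval. So the furrow lies within a bounded distance of a vertical line, and it is travelled upward exactly when $\tau$ moves $I_{m,n}$ forward, that is, when $n$ is even. There are only four furrows up to $L$, so their distances from the lines through the points $(n,2m,0)$ are uniformly bounded. This is the second item, and the proof is complete.

\section{Consequences and questions}\label{sec:final}

Consider the space of closed curves in $S^3$ up to reparametrization, with the Fr\'echet metric. The M\"obius group $G$ acts continuously on it.

\begin{corollary}
This space carries a $G$-invariant probability measure which is concentrated on curves that fill $S^3$.
\end{corollary}
\begin{proof}
The class of $f$ is fixed by $\Gamma$. Push forward the Haar probability measure of $G/\Gamma$ by the map $g\Gamma\mapsto g\circ f$.
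\end{proof}

The second consequence uses an argument of Tholozan, in the form given in \cite{FMP}.

\begin{corollary}
The action of $\Gamma$ on $S^3$, with its Lebesgue measure class, is measurably conjugate to a minimal action on the circle by $C^1$ diffeomorphisms.
\end{corollary}
\begin{proof}
By Theorem~\ref{thm:fibers}, the spherical measure pulls back under $f$ to a measure $\nu$ on $\bS$ with full support and no atoms, and $f$ is an isomorphism of measure spaces. Use $\nu$ as arclength on $\bS$. The Radon--Nikodym derivative of $g\in\Gamma$ at $x$ is then $|g'(f(x))|^3$, where $|g'|$ is the conformal factor of $g$. This function is positive and continuous, so $g$ acts as a $C^1$ diffeomorphism.
\end{proof}

Our construction relies on two features of $P$. The boundary lines of every region $\Omega_F$ are parabolic, which closes up the loops (Proposition~\ref{prop:curve}). Faces that meet have regions whose boundary lines do not cross, which makes the splices commute (Proposition~\ref{prop:transport}). We do not know whether the method extends to the right-angled polytopes of dimensions $5$ to $8$ in \cite{PV}. Since it uses the cusps, it does not apply to closed hyperbolic 4-manifolds, and so it gives no new Anosov flow through \cite{FMP}.

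\end{document}
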